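# Extension of pluricanonical forms in Kähler degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pluricanonical forms extend from any smooth, multiplicity-one component of a fibre of a Kähler degeneration. It follows that plurigenera are lower semicontinuous under arbitrary Kähler degenerations, and invariant in Kähler families with canonical singularities. We also determine the Lelong numbers of minimal metrics on klt adjoint classes. This solves an extension problem of Matsumura and answers a question of Cao and Păun. The main tool is a transcendental Wronskian, which replaces the auxiliary ample line bundle in Siu's method.

## 1. Results

### What was known

Write $P_m(Z)$ for the $m$-th plurigenus of a resolution of a compact variety $Z$. Siu [Si] proved that $P_m$ is constant in smooth projective families. Păun [Pa] simplified the proof, and Chi–Wang–Wang [CWW], among others, obtained twisted extension theorems. Takayama [Ta] treated singular fibres: the components $D_i$ of a fibre of a projective degeneration satisfy $\sum P_m(D_i)\le P_m(X_t)$. All these proofs use an auxiliary ample line bundle.

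In the Kähler setting the best results were the following.

* **Smooth families.** Li–Păun–Wang–Zhou [LPWZ] proved Siu's conjecture on invariance of plurigenera for submersions with Kähler total space, using the Kähler minimal model program [HX]. A logarithmic version for smooth families with Kähler fibres is in [Log].
* **Singular fibres.** Matsumura [Ma, Problem 1.8] asked whether pluricanonical sections extend from a simple normal crossing fibre when $K_X$ is relatively nef. He proved this if $K_X$ has a semipositive metric with zero Lelong numbers. Chen–Rao–Wang [CRW] proved it if the family is smooth or if $K_X$ is big on a component of the fibre. For families of threefolds with canonical singularities, see the references in [CRW].
* **Minimal metrics.** Cao–Păun [CP], extending a result of OpenAI in the nef case, determined the Lelong numbers of minimal metrics on pseudoeffective klt adjoint bundles over projective manifolds. They ask for the Kähler analogue in [CP, §4].

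### What is new

Let $f:X\to\Delta$ be a proper surjective holomorphic map with connected fibres, from a Kähler manifold $(X,\omega)$ of dimension $n+1\ge2$ to a disc. The fibre $X_0$ may be reducible, nonreduced and arbitrarily singular.

**Theorem A.** *Let $L$ be a line bundle on $X$ with a smooth semipositive metric. Let $D$ be a smooth irreducible component of $X_0$ of multiplicity one. For every $m\ge1$ and $\sigma\in H^0(D,mK_D+L)$, there is $\tilde\sigma\in H^0(X,mK_X+L)$ that equals $\sigma\wedge(df)^{m}$ on $D$ and vanishes on $X_0-D$.*

**Corollary B.** *Let $\mathcal X$ be a reduced irreducible complex space admitting a Kähler resolution. Let $\mathcal X\to\Delta$ be proper and surjective, with $\mathcal X_t$ irreducible for $t\neq0$.*

1. *If $D_1,\dots,D_r$ are the irreducible components of $\mathcal X_0$, then $\sum_iP_m(D_i)\le P_m(\mathcal X_t)$ for all $m\ge1$ and all small $t\ne0$.*
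2. *If all fibres have canonical singularities, then $P_m(\mathcal X_t)$ is independent of $t$.*

Let $\kappa\in c_1(K_X)$ be the curvature form of the metric induced by $\omega$. Let $\alpha$ be a smooth closed real $(1,1)$-form admitting an $\alpha$-psh function $\psi$ with $e^{-\psi}\in L^1_{loc}$. Put $\theta_\lambda=\kappa+\alpha+\lambda\omega$. For a prime divisor $E$ on a modification, $\operatorname{ord}_E$ denotes the generic Lelong number along $E$.

**Theorem C.** *Let $X'$ be the preimage of a sufficiently small disc around $0$. Suppose that $X'$ carries a $\theta_\lambda$-psh function for every $\lambda>0$. Then it carries a $\theta_0$-psh function $V$ such that*
$$\operatorname{ord}_EV=\lim_{\lambda\downarrow0}\ \inf\{\operatorname{ord}_E\varphi:\varphi\in \mathrm{PSH}(X',\theta_\lambda)\}$$
*for every prime divisor $E$ on a smooth projective modification of the preimage of any subdisc.*

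**Corollary D.**

1. *If $K_X$ is $f$-nef, then $H^q(X,mK_X)\to H^q(X_0,mK_X|_{X_0})$ is surjective for all $q\ge0$ and $m\ge1$.*
2. *Let $M$ be a compact Kähler manifold with Kähler form $\omega$, and let $(M,B)$ be klt with $K_M+B$ pseudoeffective. Let $T_\lambda$ be a current with minimal singularities in $c_1(K_M+B)+\lambda\{\omega\}$. Then $\nu(T_0,x)=\lim_{\lambda\downarrow0}\nu(T_\lambda,x)$ for all $x\in M$.*

Part 1 solves Matsumura's problem, and part 2 answers the question of Cao and Păun. For a submersion, Theorem A gives a new proof of the extension theorem of [LPWZ]. We use neither the minimal model program nor any of the preprints cited above. We do not treat the multiplier-ideal twists of [CWW].

### The idea

The Wronskian along the fibres of sections of a line bundle $H$ is a section of $aH+bK_{X/\Delta}$. It adds canonical class without any vanishing theorem. In §3 we construct an analogue for psh weights in transcendental classes. We iterate it in two ways: as the inductive step of Siu's tower (§4), and as a discrete Kähler–Ricci flow (§5).

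The envelopes with prescribed poles and their energy are in the spirit of [BB] and [RWN]. In §6 we use extrapolated envelopes as in [DDL], approximated as in [Be].

## 2. Conventions and tools

After rescaling, $f$ is defined over $\{|t|<2\}$ and is a submersion outside $X_0$. We also write $t$ for $f$. Put $X[r]=\{|t|<r\}\subset X$ and $X'=X[1]$.

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\Omega_u=\Omega+dd^cu$ and $x_+=\max(x,0)$. Quasi-psh functions are not identically $-\infty$.

Write $\omega^{n+1}=dV\wedge dd^c|t|^2$, so that $dV$ is a volume form on the fibres wherever $df\ne0$. A *chart at $x$* is a coordinate system $z$ on the fibre through $x$, centred at $x$. Put
$$J(z)=\log\frac{(dd^c|z|^2)^n}{dV}(x).$$
If $(t,y)$ are local coordinates on $X$ and $z=y-y(x)$, then $dd^cJ=-\kappa$ as a function of $x$.

### Energy

On a compact Kähler $d$-fold, the energy of a bounded $\Omega$-psh function is $\mathcal E(u)=\sum_{j=0}^d\int u\,\Omega_u^j\Omega^{d-j}$. It is increasing, concave and continuous along decreasing sequences. It satisfies (see [BB])
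$$(d+1)\!\int(u'-u)\Omega_{u'}^d\le \mathcal E(u')-\mathcal E(u)=\sum_j\int(u'-u)\Omega_{u'}^j\Omega_u^{d-j}\le(d+1)\!\int(u'-u)\Omega_u^d.\tag{2.1}$$
The middle equality holds for all bounded quasi-psh functions. For smooth data on a smooth family,
$$dd^c\mathcal E(u_t)=f_*(\Omega_u^{d+1}-\Omega^{d+1}).\tag{2.2}$$

### Regularizations and models

Let $\varphi$ be $\theta$-psh on $X[r]$, and let $r'<r$. Demailly's construction ([D1], [DP, Theorem 3.2]) glues local Bergman kernels, and so applies near $\overline{X[r']}$. It gives $(\theta+\epsilon\omega)$-psh *regularizations* $\hat\varphi$ decreasing to $\varphi$, with $\epsilon\to0$.

Each $\hat\varphi$ has the singularities of $k^{-1}\log\sum|g_i|^2$, where the $g_i$ generate the multiplier ideal $\mathcal I(k\varphi)$ and $k\to\infty$. In particular $e^{k(\hat\varphi-\varphi)}\in L^1_{loc}$ and $\operatorname{ord}_E\hat\varphi\to\operatorname{ord}_E\varphi$. On any sufficiently high projective modification $\mu$, with smooth source $Y$, the current $\mu^*(\theta+\epsilon\omega+dd^c\hat\varphi)$ is a smooth semipositive form plus an effective divisor.

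Choose $\chi\le0$ such that $\mu^*\omega_\chi$ is a Kähler form plus an effective exceptional divisor. For $\delta>0$ put $\rho=\hat\varphi+\delta\chi$ and $\theta'=\theta+(\epsilon+\delta)\omega$. Then $\mu^*\theta'_\rho$ is a Kähler form $\Omega$ plus an effective divisor. We call $(Y,\Omega,\rho)$ a *model* of $\varphi$.

Let $Z$ be the union of the poles of $\hat\varphi$ and the image of the exceptional locus. Off $Z$ we have, for some $c>0$ and any $w$,
$$\Omega+dd^c(w-\hat\varphi)\ge\theta_w+c\,\omega.\tag{2.3}$$
So if $w\le\varphi$ is $\theta$-psh on the total space or on a fibre, then $w-\hat\varphi$ extends to a nonpositive $\Omega$-psh function on $Y$ or on the strict transform of that fibre.

The number $\operatorname{vol}\Omega=\int_{Y_t}\Omega^n$ is independent of $t$. A positive current $T$ in a nef class satisfies $\int T_{ac}^n\le\{T\}^n$ [Bo]. Hence, for such $w$ on a fibre $X_t$ with $t\neq0$,
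$$\int_{X_t}(\theta_w)^n_{ac}\le\operatorname{vol}\Omega.\tag{2.4}$$

On relatively compact subsets of a Kähler manifold $(Y,\Omega)$, every $\Omega$-psh function is a decreasing limit of smooth strictly $\Omega$-psh functions [BK].

### Other results used

* **[Y, Theorem 4].** On a compact Kähler $d$-fold, let $F(x,s)>0$ be smooth and nondecreasing in $s$, with $\int F(\cdot,s)\Omega^d=\int\Omega^d$ for some $s$. Then $\Omega_u^d=F(\cdot,u)\Omega^d$ has a smooth solution with $\Omega_u>0$.
* **[GL, Theorem 1.1].** On a compact complex $d$-fold with smooth boundary, consider the Dirichlet problem for $\Omega_u^d=F(\cdot,u)\omega^d$, with $F>0$ smooth. If there is a smooth strictly $\Omega$-psh subsolution with the given boundary values, there is a smooth strictly $\Omega$-psh solution above it.
* **[DP, Theorem 0.9].** In a smooth family of compact Kähler manifolds over a connected manifold, consider a flat class of type $(1,1)$ that is Kähler on one fibre. It is Kähler on the fibres over an open set whose complement lies in a countable union of proper analytic subsets.
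* **[D2].** Let $\phi$ be psh on a ball, and let $s$ be holomorphic on $\{z_1=0\}$ with $\int|s|^2e^{-\phi}<\infty$. Then $s$ has an extension $F$ with $\int|F|^2|z_1|^{2\delta-2}e^{-\phi}<\infty$ for all $\delta>0$.
* **[CDM, Theorem 1.1],** applied with the function $\log|t|^2$. If a line bundle $N$ on $X'$ has a semipositive singular metric with multiplier ideal $\mathcal I$, then
$$H^q(X',(K_X+N)\otimes\mathcal I)\to H^q(X',(K_X+N)\otimes\mathcal I/t\mathcal I)$$
is surjective for all $q$.

### Two lemmas

In both lemmas $A>0$ is fixed and $3/4\le r\le1$.

**Lemma 2.1.** *Let $\varphi$ be $A\omega$-psh on $X[r]$, and let $I(t)$ be its mean on $X_t$ with respect to $\omega^n$. Then, with $C$ independent of $\varphi$ and $r$,*
$$\sup\varphi\le\operatorname*{ess\,sup}_{1/2<|t|<r}I+C,\qquad \sup\varphi\le\limsup_{|t|\to r}I+C.$$

*Proof.* Green's formula gives $\sup_{X_t}\varphi\le I(t)+C$ for $|t|\ge1/2$. The $A\omega$-psh functions on $X[2/3]$ whose maximum is $0$ and is attained on $\overline{X[1/2]}$ form a relatively compact set in $L^1_{loc}$. So $\sup_{X[1/2]}\varphi\le\sup_{1/2<|t|<2/3}\varphi+C$. This proves the first bound.

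Next, $dd^cI\ge-Cf_*(\omega^{n+1})$. The measure $f_*(\omega^{n+1})$ has a bounded potential on the unit disc, because the functions $\log|f-a|$, $|a|\le1$, are bounded in $L^1(X')$. The maximum principle on the disc gives the second bound. ∎

Call $E$ *vertical* if it lies over a single point $t_1$, with $|t_1|<1$. In that case put
$$\operatorname{val}=\operatorname{ord}_E/\operatorname{ord}_E(t-t_1),\qquad \ell=\log|(t-t_1)/2|^2.$$
Thus $\ell\le0$ on $X'$ and $\operatorname{val}\ell=1$.

**Lemma 2.2** (compare [BFJ]). *There is $C_E\ge1$ with the following property. If $|t_1|<r$, $\varphi$ is $A\omega$-psh on $X[r]$ and $\operatorname{val}\varphi\ge C_E$, then $\varphi-\ell$ is locally bounded above.*

*Proof.* Take a modification with Kähler form $\omega'$ whose fibre $\sum b_iE_i$ over $t_1$ has simple normal crossings and contains $E$. Put $x_i=\operatorname{ord}_{E_i}\varphi/b_i$.

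The current $A\omega+dd^c\varphi-\sum b_ix_i[E_i]$ is positive and has zero generic Lelong number along each $E_j$. By regularization, its class has nonnegative degree on $E_j\cdot\omega'^{\,n-1}$. Thus
$$\sum_{i\ne j}(x_i-x_j)\,b_i\,E_i\cdot E_j\cdot\omega'^{\,n-1}\le C\quad\text{for all }j.$$
Start from the smallest $x_j$ and move through the connected dual graph. This bounds $\max x_i-\min x_i$. So if $\operatorname{val}\varphi$ is large, all $x_i\ge1$. ∎

## 3. The transcendental Wronskian

**Proposition 3.1.** *Let $\varphi$ be $\theta$-psh on $X[r]$. Let $D\subset X[r]$ be a smooth, multiplicity-one component of a fibre, with $\varphi|_D\not\equiv-\infty$. Let $\varepsilon>0$ and $b=(n+1)\varepsilon$. There is a function $W=W_\varepsilon\varphi$ on $X[r]$, either $(\theta+\varepsilon\kappa)$-psh or identically $-\infty$, with the following properties.*

**(U)** *For almost every $x\in X[r]$: if $z$ is a chart at $x$ onto the unit ball $\mathbb B$, and $dd^ch=\theta$ on $\mathbb B$ with $h(0)=0$, then*
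$$W(x)\le\sup_{\mathbb B}(\varphi+h)+\varepsilon J(z).$$

**(L)** *For almost every $x\in D$: let $z$ be a chart at $x$, and let $Z_0\not\ni x$ be an analytic subset of $D$. Let $w\le\varphi$ be smooth on $D\setminus Z_0$. Let $\phi\le0$ be smooth on $D\setminus(Z_0\cup\{x\})$ and equal to $\log|z|^2$ near $x$. If $w$ and $w+2b\phi$ are $\theta$-psh on $D\setminus Z_0$, then*
$$W(x)\ge w(x)+\varepsilon J(z).$$

### Step 1. An invariant of a pointed Kähler manifold

Let $(M,\Omega)$ be a compact Kähler $n$-fold, and let $z$ be coordinates centred at $x\in M$. Let $\phi\le0$ be smooth off $x$ and equal to $\log|z|^2$ near $x$.

On the blow-up of $x$, with exceptional divisor $P$, the form $\Gamma=[P]-dd^c\phi$ is smooth. Put $\Omega(a)=\Omega-a\Gamma$, so that $\Omega(a)|_P=a\,\omega_{FS}$. Let $\mathcal E_a$ and $\mathcal E^P_a$ be the energies for $\Omega(a)$ on the blow-up and on $P$.

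Call $x$ *good* if the class of $\Omega(b)$ is Kähler, and assume that $x$ is good. For a smooth strictly $\Omega$-psh function $q$ on $M$, let $\xi_a$ be the largest $\Omega(a)$-psh function with $\xi_a+a\phi\le q$. Define
$$\mathcal R[q]=\int_0^b\mathcal E_a^P(\xi_a)\,da.$$
This is increasing in $q$. We claim that
$$\mathcal R[q]=\frac{\mathcal E_0(q)-\mathcal E_b(\xi_b)}{n+1}-c_\phi,\qquad c_\phi=\int_0^b\!\!\int\phi\,\Omega(a)^n\,da.\tag{3.1}$$

The functions $\xi_a$ are uniformly bounded and concave in $a$ on $[0,b']$ for some $b'>b$. So they are uniformly Lipschitz in $a$ on compact subintervals of $(0,b]$. Put $T_a=\Omega(a)+dd^c\xi_a$. By Bedford–Taylor theory, $T_a^n$ is carried by $\{\xi_a+a\phi=q\}$.

Fix such a subinterval. Truncate $\phi$ close to $P$ to get a smooth function $\phi'$ such that $\xi_a+a\phi'-q$ is nonpositive, and such that both it and $\phi'-\phi$ vanish $T_a^n$-almost everywhere. For $a'=a+h$ put
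$$g=\xi_{a'}-\xi_a+h\phi'=O(h),\qquad m_j=\int g\,T_{a'}^jT_a^{n-j}.$$
Then $m_0\le0\le m_n$. The difference $T_{a'}-T_a-dd^cg$ is $h$ times a fixed smooth form, and $\int g\,dd^cg\wedge T_{a'}^jT_a^{n-1-j}\le0$. So $m_{j+1}-m_j\le Ch^2$, and hence every $m_j$ is $O(h^2)$. By (2.1),
$$\mathcal E_a(\xi_{a'})-\mathcal E_a(\xi_a)=-(n+1)h\int\phi\,T_a^n+o(h).$$

For a fixed function $\xi$, with $T=\Omega(a)+dd^c\xi$, expansion and the Poincaré–Lelong formula give
$$-\frac{\partial_a\mathcal E_a(\xi)}{n+1}=\sum_{j<n}\int\xi\,\Gamma\,T^j\Omega(a)^{n-1-j}=\mathcal E_a^P(\xi)-\int\phi\,(T^n-\Omega(a)^n).$$
Adding the two variations,
$$\frac d{da}\mathcal E_a(\xi_a)=-(n+1)\Big(\mathcal E_a^P(\xi_a)+\int\phi\,\Omega(a)^n\Big).$$

It remains to check that $\mathcal E_a(\xi_a)\to\mathcal E_0(q)$ as $a\to0$. Take a smooth competitor $\xi$ for $\xi_b$. Then
$$(1-a/b)q+(a/b)\xi\le\xi_a\le q-a\phi.$$
Comparing $\xi_a$ with the left side by (2.1) gives the limit. This proves (3.1).

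Write $\mathcal R=\mathcal R[0]$. It depends on $\phi$ only through the linear part of $z$. On $(\mathbb P^{n-1},\omega_{FS})$, the energy of $\log(|Az|^2/|z|^2)$ equals $\log|\det A|^2$. Indeed, both are continuous homomorphisms $GL_n\to\mathbb R$, and they agree on scalars. Hence
$$\text{replacing $z$ by $Az$ decreases $b^{-n}\mathcal R$ by $\varepsilon\log|\det A|^2$.}\tag{3.2}$$

### Step 2. Plurisubharmonicity

Take a model $(Y,\Omega,\rho)$ of $\varphi$ over $X[r']\supset D$. Let $X^\circ$ be the set of points $x\notin Z\cup X_0$ that are good points of a smooth fibre of $Y$. By [DP], applied to the family of blow-ups, $X^\circ$ is open, and it is either empty or has pluripolar complement.

If $X^\circ$ is empty, put $W_\rho=-\infty$. Otherwise define on $X^\circ$
$$W_\rho=\rho+b^{-n}\mathcal R+\varepsilon J(z).$$
By (3.2) this does not depend on $z$. We show that it is $(\theta'+\varepsilon\kappa)$-psh. In local coordinates $(t,y)$, with $z=y-y(x)$ and $\phi$ a fixed cutoff of $\log|z|^2$, this means that $\mathcal R$ is $b^n\Omega$-psh.

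By (3.1) and smooth approximation, $\mathcal R$ is the infimum of $-\mathcal E_b(\xi)/(n+1)-c_\phi$ over smooth $\xi$ satisfying
$$\Omega(b)+dd^c\xi>0,\qquad \xi+b\phi<0.\tag{3.3}$$
These conditions persist when $x$ moves. So $\mathcal R$ is upper semicontinuous and locally bounded. It suffices to prove the submean inequality along holomorphic sections $x(t)$ over small closed discs $\bar B$, since nonvertical directions are dense.

Blow up $Y|_{\bar B}$ along such a section. The objects $\phi$, $\Gamma$, $\Omega(a)$ are defined on the total space, and $\Omega(a)$ restricts to $x^*\Omega+a\,\omega_{FS}$ on the exceptional divisor. Therefore
$$f_*\big(\Omega(b)^{n+1}-\Omega^{n+1}\big)=-(n+1)\int_0^bf_*(\Gamma\wedge\Omega(a)^n)\,da=-(n+1)\big(b^nx^*\Omega-dd^cc_\phi\big).\tag{3.4}$$

Let $k>\mathcal R$ be continuous on $\partial B$. By a partition of unity in $t$ and concavity of the energy, there is a smooth $\xi$ that satisfies (3.3) on every fibre and has $-\mathcal E_b(\xi_t)/(n+1)-c_\phi<k$ on $\partial B$.

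Adding to $\xi$ a large multiple of the quadratic defining function of $B$ makes it strictly $\Omega(b)$-psh on the total space. So by [GL], for small $\delta'>0$ there is a smooth $U$, equal to $\xi$ over $\partial B$, such that $\Omega(b)_U>0$ and $\Omega(b)_U^{n+1}$ is $\delta'$ times a fixed volume form.

Let $q$ be a regularized maximum of $0$ and $U+b\phi$ that vanishes over $\partial B$. It vanishes near the section, so it is smooth and strictly $\Omega$-psh on $Y|_{\bar B}$. Put
$$H(t)=\frac{\mathcal E_0(q_t)-\mathcal E_b(U_t)}{n+1}-c_\phi.$$
Since $U+b\phi\le q$ and $q\ge0$, formula (3.1) gives $H\ge\mathcal R[q_t]\ge\mathcal R$ on $B$. On $\partial B$ we have $H<k$. By (2.2) and (3.4),
$$b^nx^*\Omega+dd^cH=\tfrac1{n+1}f_*\big(\Omega_q^{n+1}-\Omega(b)_U^{n+1}\big)\ge-C\delta'\,dd^c|t|^2.$$
Letting $\delta'\to0$ and then $k\downarrow\mathcal R$ gives the submean inequality.

### Step 3. Upper bound and extension

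Let $z$ be a chart at $x\in X^\circ$ onto $\mathbb B$. Let $dd^ch'=\theta'$ with $h'(0)=0$, and suppose $s=\sup_{\mathbb B}(\rho+h')<\infty$.

The function $\rho+h'+\xi_a+a\phi$ extends to a psh function on $\mathbb B$. It is at most $s$ and has a pole of order $a$ at $0$. So it is at most $s+a\log|z|^2$. Thus $\xi_a|_P\le s-\rho(x)$, and
$$W_\rho(x)\le\sup_{\mathbb B}(\rho+h')+\varepsilon J(z).\tag{3.5}$$

Outside an analytic set of codimension two, the fibres are locally the level sets of a power $y_0^k$ of a coordinate. There we can use charts of fixed size, with $J$ bounded above. So $W_\rho$ is locally bounded above there. It therefore extends across the closed pluripolar complement of $X^\circ$, and then across codimension two, as a $(\theta'+\varepsilon\kappa)$-psh function.

### Step 4. Lower bound

Take data as in (L), with $x\notin Z$ and $df(x)\ne0$. Let $Z_1\subset D$ be the union of $Z_0$, $Z\cap D$ and $\{df=0\}\cap D$. Choose a quasi-psh function $\phi_1\le0$ on $D$ that is smooth off $Z_1$ and equals $-\infty$ on $Z_1$.

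By (2.3), for small $\eta>0$ the function $w+2b\phi-\hat\varphi+\eta\phi_1-\eta$ is negative and strictly $\Omega$-psh on $D\setminus Z_1$. Outside a small neighbourhood of $x$, replace it by its regularized maximum with a very negative constant. The result $u$ is constant near $Z_1$. Near $x$, the function $u-2b\log|z|^2$ is smooth and strictly $\Omega$-psh.

Extend $z$ holomorphically to a neighbourhood of $x$ in $X$, and let $x_t$ be the section $z=0$. Extend $u$ to a neighbourhood of the fibre in $Y$, with the pole $2b\log|z|^2$ along this section, smooth elsewhere, and constant away from a compact part of $D\setminus Z_1$. On nearby fibres, $u$ is still negative and strictly $\Omega$-psh.

Hence $x_t$ is good, and $\xi_a\ge\frac a{2b}(u-2b\phi)$. On $P$, the function $u-2b\phi$ is a negative constant, so $b^{-n}\mathcal R(x_t)\ge(u-2b\phi)(x_t)$. Let $x_t\to x$, use upper semicontinuity, and let $\eta\to0$. We get
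$$W_\rho(x)\ge w(x)+\delta\chi(x)+\varepsilon J(z).\tag{3.6}$$

### Step 5. The limit

Take models over $X[r_j]$, with $r_j\uparrow r$, such that $\hat\varphi_j\to\varphi$ in $L^1_{loc}$, $\epsilon_j+\delta_j\to0$ and $\|\delta_j\chi_j\|_{L^1(D)}\le2^{-j}$. By Step 3 and the maximum principle, the $W_{\rho_j}$ are locally uniformly bounded above.

Let $W$ be the upper semicontinuous regularization of $\limsup W_{\rho_j}$. Then (L) follows from (3.6). For (U), apply (3.5) on smaller concentric balls and use Hartogs' lemma. ∎

## 4. The tower and a mean estimate

In the situation of Theorem A, let $m\alpha$ be the curvature form of $L$. For $\sigma\neq0$, the function $\varphi_\sigma=\frac1m\log|\sigma\wedge(df)^m|^2$ is $\theta_0$-psh on $D$.

**Lemma 4.1.** *For every $\lambda>0$ there is a $\theta_\lambda$-psh function $\Xi$ on $X'$ with $\Xi|_D\ge\varphi_\sigma$.*

*Proof.* By compactness of $D$, at every $x\in D$ with $df(x)\ne0$ we can choose $z$ and $\phi$ as in (L) such that, with uniform constants,
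$$dd^c\phi\ge-C\omega,\qquad J(z)\ge\log|df|^2(x)-C\ge\varphi_\sigma(x)-C'.$$
Fix $\varepsilon$ with $2(n+1)\varepsilon C\le1$.

For $s\in\varepsilon\mathbb N$ we construct $(\omega+s\theta_0)$-psh functions $\Xi_s$ with $\Xi_s|_D\ge s\varphi_\sigma$. Start from $\Xi_0=0$ and put $\Xi_{s+\varepsilon}=W_\varepsilon\Xi_s+\varepsilon C'$. The curvature condition holds because $\alpha\ge0$. By (L) with $w=s\varphi_\sigma$, the lower bound holds almost everywhere on $D$, hence everywhere.

Take $\Xi=\Xi_s/s$ with $s\ge1/\lambda$. ∎

This lemma gives no control as $\lambda\to0$. Obtaining that control is the purpose of Theorem C.

For a $\theta$-psh function $\varphi$ on a smooth fibre, put
$$\beta_\varepsilon\varphi(x)=\inf_{z,h}\Big\{\varepsilon^{-1}\big(\sup_{\mathbb B}(\varphi+h)-\varphi(x)\big)+J(z)+n\log\varepsilon\Big\},$$
with $z,h$ as in (U). Then (U) says that, almost everywhere,
$$W_\varepsilon\varphi+n\varepsilon\log\varepsilon\le\varphi+\varepsilon\,\beta_\varepsilon\varphi.\tag{4.1}$$
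Integrals involving $\beta_\varepsilon\varphi$ may be read as upper integrals.

**Lemma 4.2.** *Let $\theta\le A\omega$ and $1/2\le|t|\le1$. There is a constant $C_0=C_0(X,\omega,A)$ with the following properties.*

1. *For small $\varepsilon$, every $\theta$-psh function $\varphi$ on $X_t$ satisfies $\int_{X_t}(\beta_\varepsilon\varphi)_+\,\omega^n\le C_0$.*
2. *Suppose $\varphi_i\to\varphi$ in $\mathrm{PSH}(X_t,\theta)$, $\varepsilon_i\to0$, and $\int(\theta_\varphi)_{ac}^n\le v$ with $v>0$. Then*
$$\limsup_i\int_{X_t}(\beta_{\varepsilon_i}\varphi_i-\log v)_+\,\omega^n\le C_0.$$

*Proof.* Let $u$ be psh on $4\mathbb B$, and let $d$ be its mean minus $u(0)$. Jensen's formula bounds the mass of $dd^cu$ on $3\mathbb B$ by $Cd$. A radial mollification $u_1\ge u$ at scale one satisfies $u_1(0)\le u(0)+Cd$, and $dd^cu_1$ is $O(d)$ with all derivatives on $2\mathbb B$. By the $dd^c$-Poincaré lemma, there is a pluriharmonic function $g$ with
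$$\sup_{\mathbb B}(u-g)-(u-g)(0)\le Cd.$$

Now work in a fixed finite atlas of coordinates $y$, and let $T=\theta_\varphi$. For a positive Hermitian matrix $H$, apply the preceding bound to a local potential of $T$ in the chart $z=\varepsilon^{-1/2}H^{1/2}(y-y(x))$. As a function of $x$, the quantity $d/\varepsilon$ is a dimensional constant times $(\operatorname{tr}_HT)*k_\varepsilon$. Here $k_\varepsilon$ is a probability kernel whose support shrinks to $0$. Thus
$$\beta_\varepsilon\varphi\le C\,(\operatorname{tr}_HT)*k_\varepsilon+\log\det H+C.$$
Taking $H=\mathrm{Id}$ proves part 1.

For part 2, subdivide the coordinate patches into small congruent cubes $Q$. On $Q$ take $H=T(2Q)/|Q|+\eta\,\mathrm{Id}$, where $T=\theta_\varphi$ is viewed as a matrix of measures. By weak convergence,
$$\limsup_i\int_Q(\operatorname{tr}_H\theta_{\varphi_i})*k_{\varepsilon_i}\le n|Q|.$$
So the upper limit in part 2 is at most $C+C\int\log^+(\det H/v)$.

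As the mesh tends to zero, $H$ stays bounded in $L^1$ and tends to $4^nT_{ac}+\eta\,\mathrm{Id}$ almost everywhere. The logarithms are therefore uniformly integrable, and we may pass to the limit. Finally let $\eta\to0$ and use $\log^+x\le x$. ∎

## 5. Uniform extension from a general fibre

In §§5–6 we assume the hypotheses of Theorem C, and normalize $\psi\le0$ near $\overline{X'}$. For $0\le\lambda\le1/4$ put
$$\mathcal P_\lambda=\mathrm{PSH}(X[1-\lambda],\theta_\lambda),\qquad V_\lambda=\sup\{\varphi\in\mathcal P_\lambda:\varphi\le0\}.$$
Then $V_\lambda\in\mathcal P_\lambda$ for $\lambda>0$. Also $V_{\lambda'}\downarrow V_\lambda$ as $\lambda'\downarrow\lambda\ge0$, because the limit is a competitor unless it is identically $-\infty$. We will show that $V=V_0$ satisfies Theorem C.

Let $v(\lambda)$ be the supremum of $\int_{X_t}(\theta_\lambda+dd^c\varphi)^n_{ac}$ over all $\varphi\in\mathcal P_\lambda$ and $0<|t|<1-\lambda$ with $\varphi|_{X_t}\not\equiv-\infty$. For $\lambda>0$ it is positive, finite and nondecreasing. Fix a sequence $\Lambda$ of continuity points of $v$ tending to $0$, and fix $0<\eta<1/10$.

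For each $\lambda\in\Lambda$, (2.4) and left continuity give a model $(Y,\Omega,\rho)$ defined near $\overline{X[1-\lambda]}$, with
$$\rho\le0,\qquad \theta'=\theta_{\lambda^-}\text{ for some }\lambda^-<\lambda,\qquad\operatorname{vol}\Omega\ge(1-\eta)v(\lambda).$$
Call $t_0\ne0$ *general* if $\int_{X_{t_0}}e^{-\psi}dV<\infty$ and, for each of these models defined over $t_0$, the fibre $Y_{t_0}$ is smooth and $X_{t_0}\not\subset Z$. Almost every $t_0$ is general.

Fix the following data:

* a vertical divisor $E$ over $t_1$, and a general $t_0\ne t_1$;
* $\lambda\in\Lambda$ with $|t_0|,|t_1|<1-\lambda$, and a number $p\ge0$;
* $\Theta\in\mathcal P_\lambda$ with $\Theta\le0$, smooth off an analytic set not containing $X_{t_0}$.

Put $v=v(\lambda)$ and $\nu=\operatorname{val}\Theta$. For $s\in\mathbb R$ define the following functions on $X[1-\lambda]$:
$$\mathcal L(s)=\log\big(e^{p\Theta}+e^{p(s+\nu\ell)}\big),\qquad G(s)=e^{(p+1)s-\mathcal L(s)}=\big(e^{p\Theta-(p+1)s}+e^{p\nu\ell-s}\big)^{-1}.$$
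Both are nondecreasing in $s$.

**Proposition 5.1.** *There exist $\Xi\in\mathcal P_\lambda$, $\theta_\lambda$-psh functions $w\le w^+$ on $X_{t_0}$ that are smooth off an analytic set, and a measure $\mathfrak m_0$ on $X_{t_0}$, such that:*

1. *$\Xi\le C_1$, $\ \Xi|_{X_{t_0}}\ge w$, and $\operatorname{val}\Xi\ge(p\nu-c_E)/(p+1)$;*
2. *$\int(w^+-w)\,\omega^n\le\lambda$;*
3. *$\mathfrak m_0\le(\theta_\lambda+dd^cw)_{ac}^n$, $\ \mathfrak m_0\le v\,G(w^+)e^{-\psi}dV$, and $\mathfrak m_0(X_{t_0})\ge(1-2\eta)v$.*

*Here $C_1$ depends only on $(X,\omega,\alpha)$, and $c_E\geq0$ only on $E$.*

*Proof.* **A subsolution.** Let $\hat\psi$ be an $(\alpha+\lambda\omega)$-psh regularization of $\psi$, with $\psi\le\hat\psi\le1$. Enlarge $Z\cap X_{t_0}$ to a proper analytic subset $Z_0$ of $X_{t_0}$, off which $\Theta$ and $\hat\psi$ are also smooth. Choose a $(\lambda-\lambda^-)\omega$-psh function $\phi_0\le0$ on $X_{t_0}$ that is smooth off $Z_0$, equals $-\infty$ on $Z_0$, and has $\int|\phi_0|\omega^n\le\lambda$.

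Let $0\le\zeta\le1$ be a cutoff with compact support in $X_{t_0}\setminus Z_0$, equal to $1$ on a fixed ball. By [Y], we can solve on $Y_{t_0}$
$$\Omega_u^n=\mathfrak m_0+\eta\,\Omega^n,\qquad \mathfrak m_0:=v\,\zeta\,G(\rho+u)e^{-\hat\psi}dV.$$
The total mass is fixed, $G(s)\to\infty$ as $s\to\infty$, and $u-\sup u$ is bounded in $L^1$. So $u\le K$ for some $K\ge0$ independent of $\zeta$.

Choose $\zeta=1$ on $\{K+\phi_0\ge\nu\ell(t_0)\}$. Put $w^+=\rho+u$ and $w=w^+ +\phi_0$. Then parts 2 and 3 hold, and
$$w\le\rho+\nu\ell\quad\text{wherever }\zeta<1.\tag{5.1}$$

**The iteration.** Fix a cutoff $\phi\le0$ of $\log|z|^2$ supported in $\mathbb B$. Choose $A_n$ such that $A_n|z|^2+2(n+1)\phi$ is psh. For small $\varepsilon$, every point of the compact Kähler manifold $(Y_{t_0},\Omega_u)$ has a chart onto $\mathbb B$ in which $\Omega_u\ge A_n\varepsilon\,dd^c|z|^2$, with $\Omega_u=2A_n\varepsilon\,dd^c|z|^2$ at the centre.

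Apply (L) with $D=X_{t_0}$. Any $\varphi\in\mathcal P_\lambda$ with $\varphi|_{X_{t_0}}\ge w$ then satisfies
$$W_\varepsilon\varphi+n\varepsilon\log(2A_n\varepsilon)\ge w+\varepsilon\log(\Omega_u^n/dV)\quad\text{a.e. on }X_{t_0}.\tag{5.2}$$

Put $\Xi_0=\rho+\nu\ell+K-\nu\ell(t_0)$, and
$$\Xi_{i+1}=\max\Big\{\rho+\nu\ell,\ \frac{W_\varepsilon\Xi_i+\varepsilon\big(n\log(2A_n\varepsilon)-\log v+\hat\psi+\mathcal L(\Xi_i)\big)}{1+(p+1)\varepsilon}\Big\}.$$
The numerator is psh with respect to
$$\theta_\lambda+\varepsilon\kappa+\varepsilon(\alpha+\lambda\omega)+\varepsilon p\,\theta_\lambda=(1+(p+1)\varepsilon)\theta_\lambda.$$
So $\Xi_i\in\mathcal P_\lambda$ for all $i$.

**Lower bound.** We have $\Xi_i\ge w$ on $X_{t_0}$, by induction. Where $\zeta<1$, this follows from (5.1). Where $\zeta=1$, the equation for $u$ gives
$$\log(\Omega_u^n/dV)\ge\log v+(p+1)w-\mathcal L(w)-\hat\psi.$$
So by (5.2), the second entry of the maximum is at least $w$ almost everywhere there.

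**Valuation.** Near a general point of $E$, take coordinates $(s,y)$ with $t-t_1=s^k$. Apply (U) to balls of fixed size in $y$. The Jacobian of the modification vanishes to finite order along $E$, so $J\le-c\log|s|^2+O(1)$. This gives
$$\operatorname{val}W_\varepsilon\varphi\ge\operatorname{val}\varphi-c_E\varepsilon.$$
Also $\operatorname{val}\mathcal L(\Xi_i)\ge p\nu$. By induction, $\operatorname{val}\Xi_i\ge(p\nu-c_E)/(p+1)$.

**Upper bound.** Let $I_i(t)$ and $b_i(t)$ be the means over $X_t$ of $(\Xi_i)_+$ and $(\beta_\varepsilon\Xi_i-\log v)_+$. We have $\mathcal L(s)\le ps_++\log2$. So (4.1) gives, for almost every $t$ with $1/2<|t|<1-\lambda$,
$$I_{i+1}(t)\le\frac{(1+p\varepsilon)I_i(t)+\varepsilon\,(b_i(t)+C_n)}{1+(p+1)\varepsilon}.\tag{5.3}$$
The right side is a convex combination. By Lemma 4.2(1) and Lemma 2.1, all $\Xi_i$ lie in the compact set
$$\mathcal K=\{\varphi\in\mathcal P_\lambda:\rho+\nu\ell\le\varphi\le K'\},$$
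with $K'$ independent of $i$ and $\varepsilon$.

Fix $t\ne t_1$ with $\rho|_{X_t}\not\equiv-\infty$. Any $L^1(X_t)$-limit $\varphi'$ of restrictions of elements of $\mathcal K$ lies below the restriction of an element of $\mathcal K$. By (2.4) and right continuity of $v$ at $\lambda$, we get $\int(\theta_\lambda+dd^c\varphi')_{ac}^n\le v$. Lemma 4.2(2) now gives
$$\limsup_{\varepsilon\to0}\ \sup_ib_i(t)\le C(X,\omega,\alpha).$$

Let $\Xi$ be an $L^1_{loc}$-limit of the functions $\Xi_i$, with $i=\lceil\varepsilon^{-2}\rceil$, along a sequence $\varepsilon\to0$. When (5.3) is iterated this many times, the weight of $I_0$ tends to zero. So for almost every $t$ in the annulus, the mean of $\Xi_+$ on $X_t$ is bounded by a constant depending only on $(X,\omega,\alpha)$. Lemma 2.1 gives $\Xi\le C_1$.

The lower bounds on $\Xi_i|_{X_{t_0}}$ and on $\operatorname{val}\Xi_i$ pass to the limit by upper semicontinuity. ∎

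## 6. Proof of Theorem C

### Step 1. $V_0\not\equiv-\infty$

Apply Proposition 5.1 with $p=0$, $\Theta=\rho$, and fixed $E$ and $t_0$. Part 3 gives $\int e^{w^+-\psi}dV\ge1$. So $\sup w^+$ is bounded below independently of $\lambda$, and by part 2 so is $\sup w$. Since $V_\lambda\ge w-C_1$ on the compact fibre $X_{t_0}$, the decreasing limit $V_0$ is not identically $-\infty$.

### Step 2. A potential with an extra pole

Let $E$ be vertical, and put $\nu_*=\lim_{\lambda\downarrow0}\operatorname{val}V_\lambda$. This is an increasing limit. Suppose for contradiction that
$$\operatorname{val}V_0\ge\nu_*+3\gamma,\qquad 0<\gamma\le1.$$
Below, $C$ denotes constants depending only on $X,\omega,\alpha,E$. We make the following choices, in order.

* Put $R=C_E/\gamma$ and $\eta=\gamma/(100R^{n+1})$.
* Choose $p\ge4/\eta$ with $(\operatorname{val}V_0+c_E)/(p+1)\le\gamma$.
* Choose a general $t_0$ with $V_0|_{X_{t_0}}\not\equiv-\infty$, such that $N:=-\ell(t_0)$ is large and $\int_{X_{t_0}}e^{-\psi}dV\le e^N$. This is possible because $e^{-\psi}$ is integrable and $|t-t_1|^{-2}$ is not.
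* Take $\lambda\in\Lambda$ small. Let $\Theta=\hat V_0-1\le0$, where $\hat V_0$ is a regularization of $V_0$ with $\nu=\operatorname{val}\Theta\ge\nu_*+2\gamma$.

Apply Proposition 5.1. On $\{w^+<\Theta-2N/p\}$ we have $G(w^+)\le e^{-2N}$. So this set has $\mathfrak m_0$-mass at most $ve^{-N}$.

By parts 1 and 2, $w^+$ is bounded above independently of $\lambda$. Hence so is $G(w^+)\le e^{w^++p\nu N}$. The Lebesgue measure in $X_{t_0}$ of
$$\{V_\lambda>V_0+1\}\cup\{w<w^+-1\}$$
tends to $0$ with $\lambda$. So the $\mathfrak m_0$-mass of this set is $o(v)$.

Outside these sets, $w\ge V_\lambda-2N/p-3$. Fix $\lambda$ small, and subtract $C_1$ from both $\Xi$ and $w$. We obtain a Borel set $S\subset X_{t_0}\setminus Z_0$ such that
$$\begin{gathered}\Xi\le V_\lambda,\qquad \operatorname{val}\Xi\ge\operatorname{val}V_\lambda+\gamma,\qquad w\le\Xi|_{X_{t_0}},\\ w\ge V_\lambda-\eta N\ \text{ on }S,\qquad \mathfrak m_0(S)\ge(1-3\eta)v.\end{gathered}\tag{6.1}$$

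So $\Xi$ has an extra pole over $t_1$, yet it is close to $V_\lambda$ on almost all of the Monge–Ampère mass of a nearby fibre. We show that this is impossible by multiplying the extra pole by $R$.

### Step 3. Amplifying the pole

Take $\lambda'>\lambda$ close to $\lambda$, and $1-\lambda'<r<1-\lambda$. Take a new model $(Y,\Omega,\rho)$ of $V_\lambda$ near $\overline{X[r]}$, with
$$\rho=\hat V+\delta\chi,\qquad \hat V\le1,\qquad \theta'\le\theta_{\lambda'}.$$
We may assume that $Y$ is smooth over $|t|=r$ and that $Y_{t_0}$ has simple normal crossings. Let $M$ be the strict transform of $X_{t_0}$.

If $\lambda'-\lambda$, and then $\delta$, are small enough, we have $\operatorname{vol}\Omega\le v(\lambda')\le(1+\eta)v$. After shrinking $S$, we also have
$$S\cap Z=\emptyset,\qquad V_{\lambda'}\le V_\lambda+1\ \text{ and }\ \delta\chi\ge-1\ \text{ on }S,\qquad \mathfrak m_0(S)\ge(1-4\eta)v.\tag{6.2}$$

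We work over $|t|\le r$. Let $g_0,g_1\le0$ be the Green functions of this disc with poles at $t_0,t_1$. Note that $g_1\ge\ell$.

By [GL], solve $\Omega_u^{n+1}=\delta'\Omega^{n+1}$ with $u\ge0$ and zero boundary values. Write $\Sigma=\Omega_u$, and take $\delta'$ so small that $\int|g_0|\,\Sigma^{n+1}\le v$. Lemma 2.1 gives $\rho+u\le C$, hence
$$\rho+u\le V_{\lambda'}+C.\tag{6.3}$$

The function
$$h=\max(\Xi-\hat V-u-2,\ \gamma g_1)$$
is $\Sigma$-psh, and $\operatorname{val}h\ge\gamma$ by (6.1). Approximate $\Xi-\hat V$ from above by smooth strictly $\Omega$-psh functions, and use a regularized maximum. This gives smooth strictly $\Sigma$-psh functions $h_i$ that vanish on the boundary, with $h\le h_i\le0$ and $\limsup h_i\le h+1$.

By [GL], solve
$$\Sigma_{k_i}^{n+1}=R^{n+1}e^{k_i-Rh_i}\,\Sigma_{h_i}^{n+1}$$
with zero boundary values. A large multiple of $|t|^2-r^2$ is a subsolution: its Monge–Ampère measure is large near the boundary, and its exponential is small elsewhere.

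At an interior maximum of $k_i-Rh_i$ we have $\Sigma_{k_i}\le R\Sigma_{h_i}$. Hence
$$k_i\le Rh_i,\qquad\Sigma_{k_i}^{n+1}\le R^{n+1}\Sigma_{h_i}^{n+1}.$$

Let $e(\varphi)$ be the energy for $\Sigma$ on $Y_{t_0}$, summed over its components with multiplicities. For smooth $\varphi$ vanishing on the boundary, Stokes' formula gives
$$e(\varphi)=\int g_0\,(\Sigma_\varphi^{n+1}-\Sigma^{n+1}).$$
Therefore
$$e(k_i)\ge R^{n+1}\big(e(h_i)-v\big).\tag{6.4}$$

### Step 4. The contradiction

On $M$ put
$$\tilde w=\max(w-\hat V-u-2,\,-\gamma N),\qquad \mathfrak m=\Sigma_{\tilde w}^n.$$
Then $\tilde w\le h_i$. By (6.1)–(6.3), on $S$ the first entry of the maximum is at least $-\eta N-C\ge-2\eta N>-\gamma N$. So (2.3) gives $\mathfrak m\ge\mathfrak m_0$ on $S$.

It follows that $\mathfrak m(M\setminus S)$ and the volume of $Y_{t_0}-M$ add up to at most $5\eta v$. Hence
$$\int_M|\tilde w|\,d\mathfrak m+\gamma N\int_{Y_{t_0}-M}\Sigma^n\le8\eta Nv.$$
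On $Y_{t_0}$ we have $h_i\ge-\gamma N$ and $k_i\le0$. So (2.1) gives
$$e(h_i)\ge-8(n+1)\eta Nv,\qquad e(k_i)\le(n+1)\Big(\int_Sk_i\,d\mathfrak m+8\eta Nv\Big).$$

Let $k$ be the upper semicontinuous regularization of $\limsup k_i$. Using (6.4), $\eta N\ge1$ and Fatou's lemma, we get
$$\int_Sk\,d\mathfrak m\ge-17R^{n+1}\eta Nv\ge-\tfrac{17}{100}Nv.\tag{6.5}$$

In particular $k\not\equiv-\infty$, so $k$ is $\Sigma$-psh. Since $k\le R(h+1)$, we have $\operatorname{val}k\ge R\gamma=C_E$. By Lemma 2.2, the function $\rho+u+k-\ell$ is $\theta_{\lambda'}$-psh on $X[r]$. By Lemma 2.1 it is at most $C$, and hence at most $V_{\lambda'}+C$.

On $S$ we have $\rho+u\ge V_{\lambda'}-2$ by (6.2). So $k\le-N+C\le-N/2$ on $S$. As $\mathfrak m(S)\ge v/2$, we get $\int_Sk\,d\mathfrak m\le-Nv/4$. This contradicts (6.5).

We have proved that $\operatorname{ord}_EV_0=\lim_{\lambda\downarrow0}\operatorname{ord}_EV_\lambda$ for every vertical $E$.

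### Step 5. Arbitrary divisors

Let $E$ be arbitrary, and let $\varphi_\lambda\in\mathrm{PSH}(X',\theta_\lambda)$ for a sequence $\lambda\to0$. By Siu's semicontinuity theorem, there is $y\in E$ at which the pullback of every $\varphi_\lambda$ has Lelong number $\operatorname{ord}_E\varphi_\lambda$.

The exceptional divisor $E'$ of the blow-up of $y$ is vertical. Since $\varphi_\lambda\le V_\lambda+O(1)$ on $X[1-\lambda]$,
$$\operatorname{ord}_EV_0\le\operatorname{ord}_{E'}V_0\le\liminf\operatorname{ord}_{E'}\varphi_\lambda=\liminf\operatorname{ord}_E\varphi_\lambda.$$
The reverse inequality in Theorem C holds because $V_0$ is $\theta_\lambda$-psh. ∎

## 7. Extension theorems

### Proof of Theorem A

We may assume $\sigma\ne0$. Let $m\alpha$ be the curvature of $L$, and take $\psi=0$. By Lemma 4.1, Theorem C applies and gives $V$. The weight $(m-1)V$ defines a semipositive metric on $(m-1)K_X+L$. Let $\mathcal I$ be its multiplier ideal.

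Near a point of $D$, write $t=z_1g$ with $D=\{z_1=0\}$. The section $\sigma\wedge(df)^m$ is represented by a function $s$ on $D$ that is divisible by $g^m$. Fix $m-1<c'<c<m$, with $c$ so close to $m-1$ that $|g|^{2(m-1-c)}$ is locally integrable on $D$. Define $q$ by $c'/c+2/q=1$.

**Comparing $V$ with the tower.** Take a regularization $\hat V$ of $V$ with $e^{(m-1)(\hat V-V)}\in L^q$ near $X_0$. Apply Theorem C to the finitely many divisors of a log resolution of $\hat V$. For $\lambda$ small, the function $\Xi$ of Lemma 4.1 then satisfies $c'\Xi\le(m-1)\hat V+O(1)$ near $X_0$. So
$$e^{c'\Xi-(m-1)V}\in L^q\quad\text{near }X_0.\tag{7.1}$$

**Local extensions.** On $D$ we have
$$|s|^2e^{-c\Xi}|g|^{-2}\le C|s|^{2(1-c/m)}|g|^{-2}\le C|g|^{2(m-1-c)}.$$
Cover $X_0$ by small balls. On those centred on $D$, apply [D2] with the weight $c\Xi+\log|g|^2$, made psh by adding a smooth function. This gives extensions $F_i$ of $s$ with
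$$\int|F_i/t|^2|z_1|^{2\delta}e^{-c\Xi}<\infty\quad\text{for all }\delta>0.$$
In particular $g$ divides $F_i$. Choose the remaining balls disjoint from $D$, and put $F_i=0$ on them. Then the sections $(F_i-F_j)/t$ are holomorphic on overlaps.

Let $F$ be either $F_i$ or $(F_i-F_j)/t$. Write
$$|F|^2e^{-(m-1)V}=\big(|F|^2|z_1|^{2\delta c'/c}e^{-c'\Xi}\big)\cdot|z_1|^{-2\delta c'/c}\cdot e^{c'\Xi-(m-1)V}.$$
The first factor is locally in $L^{c/c'}$. The second is in $L^q$ for small $\delta$, and the third is in $L^q$ by (7.1). By Hölder's inequality, $F\in\mathcal I$.

**Gluing.** The $F_i$ therefore define a section of $(mK_X+L)\otimes\mathcal I/t\mathcal I$. By [CDM] it lifts to $X'$, and the lift has the required restriction to $X_0$. The sheaf $f_*(mK_X+L)$ is coherent, so Cartan's Theorem B gives a section over the original disc with the same restriction. ∎

### Proof of Corollary B

(1) Take a Kähler resolution whose central fibre has simple normal crossing support. Make the base change $t=s^k$, where $k$ is divisible by all the multiplicities. Then normalize and resolve. These operations are projective, so after shrinking the disc the new total space $X$ is Kähler.

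We can arrange that each $D_i$ is dominated by a smooth component $D_i'$ of $X_0$ of multiplicity one. The map $D_i'\to D_i$ is generically finite, so $P_m(D_i)\le P_m(D_i')$.

By Theorem A, the image of $f_*(mK_X)\otimes\mathbb C(0)$ in $\bigoplus_iH^0(D_i',mK_X)$ contains $\bigoplus_iH^0(D_i',mK_{D_i'})$. The sheaf $f_*(mK_X)$ is locally free, and its rank is at most the plurigenus of every smooth fibre. The inequality follows.

(2) The fibres are normal, so $\mathcal X$ is normal. Let $r$ be the rank of the direct image of $\omega_{\mathcal X}^{[m]}$. The restriction of this reflexive sheaf to $\mathcal X_t$ is torsion-free, so it injects into $\omega_{\mathcal X_t}^{[m]}$. Since $\mathcal X_t$ has canonical singularities, this gives $r\le P_m(\mathcal X_t)$.

Conversely, near $\mathcal X_t$ take a Kähler resolution $X$ in which the strict transform of $\mathcal X_t$ is smooth. It has multiplicity one. Theorem A gives $P_m(\mathcal X_t)\le\operatorname{rank}f_*(mK_X)\le r$. ∎

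### Proof of Corollary D

(1) Relative nefness means that, for each $\lambda>0$, every fibre has a neighbourhood carrying a smooth strictly $(\kappa+\lambda\omega)$-psh function. Glue these functions by a partition of unity in $t$, and add a large multiple of $|t|^2$. This gives a smooth $(\kappa+\lambda\omega)$-psh function on $X'$.

By Theorem C with $\alpha=0$, there is a $\kappa$-psh function $V$ on $X'$ with zero Lelong numbers. Skoda's lemma gives $\mathcal I((m-1)V)=\mathcal O$. Now apply [CDM], and then Cartan's Theorem B to $R^qf_*(mK_X)$.

(2) Apply Theorem C to $M\times\Delta$, with $\alpha+dd^c\psi=[B\times\Delta]$. Let $E$ be the exceptional divisor of the blow-up of $x$. The pullbacks of the potentials of $T_\lambda$ are competitors, so
$$\operatorname{ord}_{E\times\Delta}V\le\lim_{\lambda\downarrow0}\nu(T_\lambda,x).$$
For almost every $t$, the slice $V|_{M\times\{t\}}$ has order $\operatorname{ord}_{E\times\Delta}V$ along $E$. Hence $\nu(T_0,x)\le\lim\nu(T_\lambda,x)$. The reverse inequality holds because $T_0+\lambda\omega$ is a positive current in the class of $T_\lambda$. ∎
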